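\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\newtheorem*{motques}{Motivating Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sing}{Sing}

\title{On the sectional genus of subvarieties of smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

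\begin{document}

\begin{abstract}
We study lower bounds for the genus of subvarieties of a hypersurface which is smooth but not necessarily general. Let $Y$ be an arbitrarily singular subvariety of more than half the dimension in a smooth complex hypersurface of degree $d\geq 2$. We prove that the geometric genus $g$ of a general curve section of $Y$ satisfies $2g-2\geq (d-3)\deg Y$, with equality exactly for linear sections. The range of dimensions is optimal. We also prove a sharp lower bound for the canonical class of extremal families of linear subspaces. As a consequence, a smooth $n$-dimensional hypersurface of degree at least four over a number field contains only finitely many $\lfloor n/2\rfloor$-planes defined over that field. For instance, a smooth quartic threefold has only finitely many rational lines.
\end{abstract}

\maketitle

\section{Introduction}

A subvariety of a hypersurface of large degree is expected to have large genus. For very general hypersurfaces this expectation has been confirmed in a long series of papers beginning with the work of Clemens, Ein and Xu (see Section \ref{sect:history}). Their method deforms the subvariety together with the hypersurface, so it says nothing about a particular smooth hypersurface. Some restriction is certainly needed, since smooth hypersurfaces of every degree can contain large linear spaces and cones.

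In this paper we determine the dimensions in which a genus bound holds on \emph{every} smooth hypersurface. In those dimensions we find the best possible bound and classify the subvarieties which attain it. No assumption is made on the singularities of the subvariety. This is essential for our applications, because the variety swept out by a family of linear spaces is usually not normal.

\subsection{The sectional geometric genus}

We work over $\CC$. Varieties are reduced and irreducible, and subvarieties are closed.

\begin{defi}
Let $Y$ be a projective variety of dimension $k\geq 1$ with a fixed embedding. The \emph{sectional geometric genus} $g(Y)$ is the genus of the normalization of the intersection of $Y$ with $k-1$ general hyperplanes.
\end{defi}

A smooth hypersurface of degree $d$ has $2g-2=(d-3)d$. The next example shows how far its subvarieties can fall below this ratio of genus to degree.

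\begin{exam}\label{exam:fermat}
Let $X\subset\PP^{n+1}$ be the Fermat hypersurface $x_0^d+\cdots+x_{n+1}^d=0$ and let $\zeta^d=-1$. For $1\leq c\leq n/2$, the equations
\[
x_0=\zeta x_1,\quad x_2=\zeta x_3,\quad \ldots,\quad x_{2c-2}=\zeta x_{2c-1}
\]
cut out in $X$ a cone with vertex $\PP^{c-1}$ over the Fermat hypersurface of dimension $n-2c$. Thus $X$ carries an $(n-2c)$-dimensional family of $c$-planes whose union has dimension $n-c$. In particular, whatever the value of $d$, there are subvarieties of sectional genus $0$ in every dimension up to $n/2$.
\end{exam}

\begin{motques}
Let $X\subset\PP^{n+1}$ be an arbitrary smooth hypersurface. Is there a lower bound for $(2g(Y)-2)/\deg Y$, growing with $\deg X$, which holds for all subvarieties $Y\subset X$ with $\dim Y>n/2$? If so, what is the optimal bound?
\end{motques}

\subsection{Genus bounds}

Our main theorem answers this question.

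\begin{theo}\label{theo:main}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\geq 2$ and let $Y\subset X$ be a subvariety of dimension $k>n/2$. Then
\[
2g(Y)-2\geq (d-3)\deg Y.
\]
Equality holds if and only if $Y$ is the intersection of $X$ with a $(k+1)$-plane.
\end{theo}

In particular, for $d\geq 4$ the subvarieties of dimension greater than $n/2$ and bounded sectional geometric genus have bounded degree. The inequality extends to smaller subvarieties provided that they move enough.

\begin{theo}\label{theo:moving}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\geq 2$. Let $Y$ be a general member of a family of subvarieties of $X$ of dimension $k\geq 1$ which sweeps out a subvariety of dimension $k+b$. If $2k+b>n$, then
\[
2g(Y)-2\geq (d-3-b)\deg Y.
\]
\end{theo}

When $2k+b\leq n$ and $d>b+1$, a $b$-dimensional family of the $k$-planes in Example \ref{exam:fermat} violates this inequality. So the hypothesis on the dimension is optimal in both theorems.

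The cones in Example \ref{exam:fermat} also show that $Y$ need not be of general type. Its linear sections of small enough dimension are.

\begin{coro}\label{coro:generaltype}
In the setting of Theorem \ref{theo:main}, let $1\leq j\leq 2k-n$ and suppose that $d\geq j^2+j+2$. Then a general $j$-dimensional linear section of $Y$ is of general type.
\end{coro}

The condition $j\leq 2k-n$ cannot be relaxed, since the sections of dimension $2k-n+1$ of those cones are again cones. Theorem \ref{theo:othertargets} gives versions of our inequality for complete intersections in any smooth projective variety and for all nondegenerate submanifolds of small codimension in projective space.

\begin{rema}
Theorem \ref{theo:main} is a higher-dimensional counterpart of the genus bounds which are conjectured for curves on an arbitrary smooth hypersurface of general type, outside an exceptional set (see \cite[\S 8]{CZ19}). We do not prove those conjectures. Our method gives no information about a rigid subvariety of dimension at most $n/2$.
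\end{rema}

\subsection{Linear subspaces}

Write $F_k(X)$ for the Fano scheme of $k$-planes in $X$. In the boundary case $2k+b=n$ of Theorem \ref{theo:moving} the members of the family can be linear spaces. The positivity then appears on the base of the family.

\begin{theo}\label{theo:planes}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\geq2$, let $k\geq 1$, and suppose that $b=n-2k\geq 1$. Let $B\subset F_k(X)$ be a subvariety of dimension $b$ whose planes sweep out a subvariety of dimension $k+b$. Let $\wt B$ be a resolution of $B$ and let $\sigma$ be the pullback of the Pl\"ucker class. Then
\[
(d-1)^k\bigl(K_{\wt B}-(d-b-2)\sigma\bigr)
\]
is linearly equivalent to an effective divisor. In particular $B$ is of general type if $d\geq b+3$.
\end{theo}

For the families in Example \ref{exam:fermat} we have $K_B=(d-b-2)\sigma$, so the coefficient is sharp. In the case $b=1$ we obtain a more precise statement.

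\begin{theo}\label{theo:odd}
Let $X$ be a smooth hypersurface of dimension $2k+1\geq 3$ and degree $d\geq 4$. Then $\dim F_k(X)\leq 1$, and every curve $B\subset F_k(X)$ has geometric genus at least $\frac{(d-1)(d-2)}{2}$. Equality holds if and only if the planes parametrized by $B$ contain a common $(k-1)$-plane.
\end{theo}

\begin{coro}\label{coro:finite}
Let $X$ be a smooth hypersurface of dimension $n\geq 2$ and degree $d\geq 4$ over a number field $K$. Then $X$ contains only finitely many $\lfloor n/2\rfloor$-planes defined over $K$.
\end{coro}

The bound on the dimension in Theorem \ref{theo:odd} and the case of even $n$ in Corollary \ref{coro:finite} are known; see \cite{Beh05} and Starr's appendix to \cite{BHB06}. The new content of the corollary is the case of odd $n$, where the set of complex planes can be infinite. The hypothesis $d\geq 4$ is needed there, because the Fermat cubic has families of planes parametrized by elliptic curves.

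\subsection{History}\label{sect:history}

Clemens \cite{Cle86} proved that a curve $Y$ on a very general hypersurface of degree $d$ in $\PP^{n+1}$ satisfies $2g(Y)-2\geq (d-2n-1)\deg Y$. Ein \cite{Ein88,Ein91} treated subvarieties of every dimension. For $Y$ of codimension $c$ in a very general hypersurface, his theorem gives
\[
2g(Y)-2\geq (d-3-2c)\deg Y.
\]
Xu \cite{Xu94} found the least genus of a curve on a very general surface in $\PP^3$ and bounded the geometric genus of divisors. Refinements and extensions are due to Voisin \cite{Voi96}, Chiantini--Lopez--Ran \cite{CLR01}, Clemens--Ran \cite{CR04}, Pacienza \cite{Pac04} and Coskun--Riedl \cite{CR19}, and most recently to Lou--Zhao \cite{LZ26} and Seo \cite{Seo26}. All of these works assume that the equations are very general. In the range $c<n/2$, Theorem \ref{theo:main} removes both this assumption and the term $2c$.

For arbitrary smooth hypersurfaces, work on linear subspaces has concentrated on the dimension of $F_k(X)$; see \cite{Beh05,Beh06,LT10,BR21,Yu26}. The closest predecessor of Theorem \ref{theo:planes} is Beheshti's result \cite{Beh06} that for $d\geq n$ an $(n-2)$-dimensional family of lines which sweeps out a divisor is not uniruled. The case $k=1$ of Theorem \ref{theo:planes} recovers this, and shows that the family is of general type once $d>n$.

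As in Zak's theorem on tangencies \cite{Zak93}, we use smoothness through the Gauss map of $X$. Chern classes attached to a family of lines were used for the dimension problem by Landsberg and Tommasi \cite{LT10}. Our argument runs as follows. Let $Y\subset X$ have codimension $c$. Along the intersection of $c$ general polar hypersurfaces, $c$ constant vector fields become tangent to the affine cone over $X$, and their wedge product is a nonzero section of the determinant of the twisted normal sheaf $N_{Y/X}(-1)$. If $\dim Y>c$, this intersection cuts $Y$ in a positive-dimensional set, and so the sheaf has non-negative degree. On the flag variety the positivity involved is an instance of Monk's formula \cite{Mon59}. The equality case is handled with the second fundamental form, in the style of Griffiths and Harris \cite{GH79}.

\section{Background}

Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\geq 2$ with equation $\Phi$. The partial derivatives of $\Phi$ define the Gauss map of $X$. This map pulls $\cO(1)$ back to the ample bundle $\cO_X(d-1)$, so it is finite. We record two standard consequences.

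\begin{lemm}\label{lemm:linearsections}
Let $n/2<k\leq n$ and set $c=n-k$.
\begin{enumerate}
\item For every $(k+1)$-plane $\Pi$, the scheme $X\cap \Pi$ is a variety of dimension $k$ whose singular locus has dimension at most $c-1$. Its sectional geometric genus is $\frac{(d-1)(d-2)}{2}$.
\item Suppose that $c\geq 1$. If a $k$-dimensional subvariety $Y\subset X$ is a cone whose vertex contains a $(c-1)$-plane, then $Y=X\cap\Pi$ for some $(k+1)$-plane $\Pi$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The intersection is transverse except at the points whose tangent hyperplane contains $\Pi$. The hyperplanes containing $\Pi$ form a $\PP^{c-1}$, so these points form a set of dimension at most $c-1\leq k-2$. Hence $X\cap\Pi$ is a hypersurface in $\Pi$ which is regular in codimension one. It is therefore reduced and irreducible, and its general curve section is a smooth plane curve of degree $d$.

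(2) The cone $Y$ lies in the tangent hyperplane to $X$ at each point of its vertex. These hyperplanes move in a family of dimension at least $c-1$, so they include $c$ independent ones. Thus $Y$ lies in a $(k+1)$-plane, and we apply (1).
\end{proof}

We will use the following three classical results.

\begin{theo}[{\cite[Theorem 2]{Kle74}}]\label{theo:kleiman}
Let a connected algebraic group $G$ act transitively on a variety $F$. Let $\psi:T\to F$ be a morphism from a variety and let $\Omega\subset F$ be closed of pure codimension $r$. Then for general $g\in G$ the set $\psi^{-1}(g\Omega)$ is empty or has pure codimension $r$ in $T$.
\end{theo}

\begin{theo}[Siu, {\cite[Theorem 2.2.15]{Laz04}}]\label{theo:siu}
If $D_1,D_2$ are nef divisors on a projective variety of dimension $j$ and $D_1^j>j\,D_1^{j-1}\cdot D_2$, then $D_1-D_2$ is big.
\end{theo}

\begin{theo}[{\cite[\S 2]{GH79}, \cite[Chapter I]{Zak93}}]\label{theo:gaussfibers}
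The closure of a general fiber of the Gauss map of a complex projective variety is a linear space.
\end{theo}

\subsection{Notation}

For a vector space or vector bundle $V$, we let $\PP(V)$ parametrize the one-dimensional \emph{subspaces} of $V$. The letter $H$ denotes the polarization, and we use the same symbol for a class and for its pullbacks. The zero cycle counts as effective. A \emph{family of subvarieties} of $X$ is a subvariety $\cY\subset B\times X$ which dominates a variety $B$ and whose general fiber over $B$ is a variety. The family \emph{sweeps out} the closure of the image of $\cY$ in $X$.

\section{Positivity of normal sheaves}

In this section we prove the inequality in Theorem \ref{theo:main} together with its variants.

\subsection{An effective class on the flag variety}

\begin{prop}\label{prop:schubert}
Let $T$ be a projective variety, let $V$ be a finite-dimensional vector space, and let
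\[
V\otimes\cO_T\twoheadrightarrow A\twoheadrightarrow M
\]
be surjections of vector bundles, where $A$ has rank $c+e$ and $M$ has rank $e$. Let $Q$ be the kernel of $A\to M$. Then the class $c_1(Q)\,c_e(M)^c\cap[T]$ is represented by an effective cycle.

More precisely, suppose that $c\geq 1$ and let $S\subset S'\subset V\otimes\cO_T$ be the kernels of the maps to $A$ and to $M$. For a general subspace $\Lambda\subset V$ of dimension $c$, the class is a positive combination of the irreducible components of
\begin{equation}\label{eq:locus}
\{\,t\in T \mid \Lambda\subset S'_t \text{ and } \Lambda\cap S_t\neq 0\,\}.
\end{equation}
\end{prop}

\begin{proof}
If $c=0$ the class is zero, so we assume that $c\geq 1$. Let $F$ be the variety of flags $S\subset S'\subset V$ of codimensions $c+e$ and $e$. Our bundles are the pullbacks of the tautological bundles $A=V/S$, $M=V/S'$ and $Q=S'/S$ under a morphism $\psi:T\to F$.

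A basis of $\Lambda$ defines a section of $M^{\oplus c}$ on $F$. Its zero scheme $Z=\{\Lambda\subset S'\}$ is a Grassmann bundle over the Grassmannian of $e$-dimensional quotients of $V/\Lambda$. So $Z$ is smooth and irreducible of codimension $ce$, and its class is $c_e(M)^c$.

Over $Z$ we have a map $\Lambda\otimes\cO_Z\to Q|_Z$ between bundles of rank $c$. It is an isomorphism at a general point, because a general subspace of codimension $c$ in $S'$ is complementary to $\Lambda$. The determinant of this map vanishes on an effective Cartier divisor $\Omega_\Lambda\subset Z$ with support $\{\Lambda\cap S\neq0\}$. Thus $\Omega_\Lambda$ is regularly embedded in $F$ with codimension $ce+1$, and its class is $c_1(Q)c_e(M)^c$.

The group $\mathrm{GL}(V)$ acts transitively on $F$ and $g\Omega_\Lambda=\Omega_{g\Lambda}$. By Theorem \ref{theo:kleiman}, for general $\Lambda$ the set $\psi^{-1}(\Omega_\Lambda)$ is empty or has pure codimension $ce+1$. This is the set \eqref{eq:locus}, and each of its components occurs in $\psi^*[\Omega_\Lambda]\cap[T]$ with positive multiplicity by \cite[Proposition 7.1]{Ful98}.
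\end{proof}

\subsection{Normal sheaves}\label{sect:normal}

Let $W$ be a smooth projective variety with an ample divisor $H$, and fix an integer $a$ and a surjection $V\otimes\cO_W\to T_W(aH)$. For $W=\PP(V)$ we always take $a=-1$ and use the Euler sequence. Let $X\subset W$ be a smooth subvariety of dimension $n$ and codimension $e\geq 1$, and set
\[
M=N_{X/W}(aH).
\]
Since $X$ is smooth, $M$ is a quotient of $V\otimes \cO_X$.

\begin{lemm}\label{lemm:flatten}
Let $f:T\to X$ be a morphism from a smooth projective variety. Let $\cT$ be a vector bundle of rank $n-c$ on $T$ with a generically injective map $\cT\to f^*T_X$. Then there are a birational morphism $\mu:T'\to T$ from a smooth projective variety, an effective divisor $R$ on $T'$, and surjections of vector bundles $V\otimes\cO_{T'}\to A\to M$, such that $Q=\ker(A\to M)$ has rank $c$ and
\begin{equation}\label{eq:c1Q}
c_1(Q)=-c_1(\cT)-K_X+acH-R.
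\end{equation}
The support of $R$ is the preimage of the locus where $\cT\to f^*T_X$ drops rank.
\end{lemm}

\begin{proof}
Let $E$ be the fiber product of $V\otimes\cO_T\to f^*T_W(aH)$ and $\cT(aH)\to f^*T_W(aH)$. It is an extension of $\cT(aH)$ by the kernel of the first map. Hence $E$ is a vector bundle with
\[
c_1(E)=c_1(\cT)+K_W-(c+e)aH,
\]
and $E\to V\otimes\cO_T$ is generically injective with cokernel of rank $c+e$.

The image of $E$ defines a rational map from $T$ to a Grassmannian. Let $\mu$ resolve this map, let $S\subset V\otimes\cO_{T'}$ be the resulting subbundle, and set $A=(V\otimes\cO_{T'})/S$. The maps $\mu^*E\to A$ and $S\to M$ vanish on a dense open set, so they vanish everywhere. Thus $A$ surjects onto $M$, and we get a generic isomorphism $\mu^*E\to S$. Let $R$ be the divisor of its determinant. Its support is as claimed, and $c_1(A)=-c_1(E)-R$. Subtracting $c_1(M)=K_X-K_W+eaH$ gives \eqref{eq:c1Q}.
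\end{proof}

\begin{prop}\label{prop:master}
Suppose that $c_e(M)=\tau H^e$ in $H^{2e}(X,\QQ)$ for some $\tau>0$. Let $Y$ be a general member of a family of $k$-dimensional subvarieties of $X$ which sweeps out a subvariety of codimension $c$, and assume that $k>ec$. Then there is a resolution $T\to Y$ and a bundle $\cT$ as in Lemma \ref{lemm:flatten} such that
\begin{equation}\label{eq:master}
(K_T-K_X+acH)\cdot H^{k-1}=c_1(Q)\cdot H^{k-1}+R\cdot H^{k-1},
\end{equation}
and both terms on the right are non-negative. If the family consists of $Y$ alone, we may take $T$ to be any resolution and $\cT$ to be its tangent bundle.
\end{prop}

\begin{proof}
Set $b=n-c-k$ and let $\wt{\cY}$ be a resolution of the total space $\cY\subset B\times X$ of the family. For general $t\in B$ the fiber $T$ of $\wt{\cY}\to B$ is a resolution of $Y$, and by generic smoothness there is an exact sequence
\[
0\to T_T\to T_{\wt{\cY}}|_T\to T_tB\otimes\cO_T\to 0.
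\]
At a general point of $T$, the differential of $\wt{\cY}\to X$ has rank $k+b$ and is injective on $T_T$. We can therefore choose a $b$-dimensional subspace of $T_tB$ whose preimage $\cT\subset T_{\wt{\cY}}|_T$ maps generically injectively to the pullback of $T_X$. This bundle has rank $n-c$ and satisfies $c_1(\cT)=-K_T$, so \eqref{eq:master} follows from \eqref{eq:c1Q}.

The class $H$ is nef on $T'$, so $R\cdot H^{k-1}\geq0$. Since $k-1-ec\geq 0$, Proposition \ref{prop:schubert} gives
\[
\tau^c\,c_1(Q)\cdot H^{k-1}=c_1(Q)\,c_e(M)^c\cdot H^{k-1-ec}\geq 0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:moving}]
Here $e=1$, $a=-1$, $M=\cO_X(d-1)$ and $K_X=(d-n-2)H$. We have $c=n-k-b<k$, so Proposition \ref{prop:master} applies. The intersection of $k-1$ general hyperplane sections of $T$ is the normalization of a general curve section of $Y$. By adjunction,
\[
2g(Y)-2=(K_T+(k-1)H)\cdot H^{k-1}.
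\]
Substituting this in \eqref{eq:master}, we find that
\begin{equation}\label{eq:defect}
2g(Y)-2-(d-3-b)\deg Y=c_1(Q)\cdot H^{k-1}+R\cdot H^{k-1}\geq 0,
\end{equation}
as required.
\end{proof}

The case $b=0$ is the inequality in Theorem \ref{theo:main}.

\begin{proof}[Proof of Corollary \ref{coro:generaltype}]
Apply Lemma \ref{lemm:flatten} to a resolution $T$ of $Y$ and its tangent bundle, and set $\gamma=c_1(A)=c_1(Q)+(d-1)H$. The class $\gamma$ is nef because $A$ is globally generated. By \eqref{eq:c1Q} we have $\gamma=K_T+(k+1)H-R$, so $K_{T'}+(k+1)H-\gamma$ is effective.

By Proposition \ref{prop:schubert}, a positive multiple of $(\gamma-(d-1)H)\cdot H^{c}$ is effective, where $c=n-k$. Intersecting with $\gamma^{i-1}H^{k-c-i}$ gives
\begin{equation}\label{eq:ratios}
\gamma^{i}\cdot H^{k-i}\geq (d-1)\,\gamma^{i-1}\cdot H^{k-i+1}\qquad\text{for }1\leq i\leq k-c.
\end{equation}
Since $H^k>0$, all of these numbers are positive. Let $T_j\subset T'$ be the intersection of $k-j$ general hyperplane sections. It is a resolution of a general $j$-dimensional linear section of $Y$, and by adjunction $K_{T_j}-(\gamma-(j+1)H)$ is effective. We have $j\leq k-c$ and $d-1>j(j+1)$. So \eqref{eq:ratios} with $i=j$ and Theorem \ref{theo:siu} show that $\gamma-(j+1)H$ is big on $T_j$. Hence $K_{T_j}$ is big.
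\end{proof}

\subsection{Other ambient varieties}

\begin{theo}\label{theo:othertargets}
Let $X\subset W$ be smooth projective varieties of dimensions $n$ and $n+e$, with $e\geq 1$. Let $Y\subset X$ be a subvariety of dimension $k$ and codimension $c$, and assume that $k>ec$.
\begin{enumerate}
\item Suppose that $H$ is ample on $W$, that $T_W(aH)$ is globally generated, and that $X$ is a complete intersection of divisors in $|d_1H|,\ldots,|d_eH|$ with all $d_i+a>0$. Then every resolution $T$ of $Y$ satisfies
\[
(K_T-K_X+acH)\cdot H^{k-1}\geq 0.
\]
\item Suppose that $W=\PP^{n+e}$, that $X$ lies in no hyperplane, and that $X$ is a complete intersection or $n\geq 3e$. Then
\[
\frac{2g(Y)-2}{\deg Y}\geq\frac{2g(X)-2}{\deg X}.
\]
\end{enumerate}
\end{theo}

\begin{proof}
In (1) we have $c_e(M)=\prod_i(d_i+a)\,H^e$, so Proposition \ref{prop:master} applies.

For (2), we claim that $K_X=\kappa H$ and $c_e(M)=\tau H^e$ in rational cohomology, with $\tau>0$. This is clear for a complete intersection. Suppose that $n\geq 3e$. Barth's theorem \cite{Bar70} states that $H^i(\PP^{n+e},\QQ)\to H^i(X,\QQ)$ is bijective for $i\leq n-e$, which provides $\kappa$ and $\tau$. By Zak's theorem on linear normality, the secant variety of a smooth nondegenerate $n$-fold in $\PP^N$ is all of $\PP^N$ when $3n>2(N-2)$. By the Fulton--Hansen theorem, the secant variety equals the tangent variety when $N<2n$. (See \cite[\S 3.4]{Laz04} for both statements.) Both conditions hold for $N=n+e$. So a general vector $v\in V$ lies in some affine tangent space of $X$, which means that the corresponding section of the globally generated bundle $M$ has a nonempty zero locus. This locus has codimension $e$ and represents $c_e(M)$. Hence $\tau>0$, proving the claim.

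Proposition \ref{prop:master} with $a=-1$ now gives $K_T\cdot H^{k-1}\geq(\kappa+c)\deg Y$. Thus $2g(Y)-2\geq(\kappa+n-1)\deg Y$, while $2g(X)-2=(\kappa+n-1)\deg X$.
\end{proof}

\section{The equality case}

We now finish the proof of Theorem \ref{theo:main}. Cutting with hyperplanes will reduce us to the situation
\begin{equation}\label{eq:reduced}
n=2c+1,\qquad k=c+1,\qquad c\geq 1,\qquad 2g(Y)-2=(d-3)\deg Y,
\end{equation}
which we assume in Section \ref{sect:local}. Both terms on the right of \eqref{eq:defect} then vanish. The vanishing of the first term restricts the second fundamental form, and forces $Y$ to be a linear section or to have a Gauss map of rank one. In the second case, the vanishing of the other term forces $Y$ to be a cone.

\subsection{The second fundamental form}\label{sect:local}

Write $\PP^{n+1}=\PP(V)$. Let $U$ be a small analytic neighborhood of a general point of $Y$ and let $y:U\to V$ be a holomorphic lift of the inclusion. We write $\partial_w$ for the derivative along a tangent vector or vector field $w$. The affine tangent spaces of $Y$ form the subbundle $S\subset V\otimes\cO_U$ spanned by $y$ and the $\partial_wy$. The quotient $A=(V\otimes\cO_U)/S$ has rank $c+1$, and we regard $A^*$ as a subbundle of $V^*\otimes \cO_U$. The second fundamental form is the symmetric tensor
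\[
\II(w,w')=\partial_w\partial_{w'}y \bmod S,
\]
and for $\eta\in A^*$ we set $\II_\eta=\langle\eta,\II\rangle$. Every section $\eta$ of $A^*$ satisfies
\begin{equation}\label{eq:derivative}
\langle\partial_w\eta,y\rangle=0,\qquad \langle\partial_w\eta,\partial_{w'}y\rangle=-\II_\eta(w,w').
\end{equation}
In particular $\partial_w\eta$ lies in $A^*$ if and only if $\II_\eta(w,\cdot)=0$.

The differential $\xi=d\Phi(y)$ is a nowhere vanishing section of $A^*$. The Gauss map of $X$ is finite, so its restriction to $Y$ is an immersion at a general point. We may thus assume that $w\mapsto\partial_w\xi$ is an injection $T_U\to V^*/\langle\xi\rangle$ at every point, and that $\II_\xi$ has constant rank. Let $K\subset T_U$ be the kernel of $\II_\xi$. By \eqref{eq:derivative} we obtain an injection
\begin{equation}\label{eq:K}
K\hookrightarrow A^*/\langle\xi\rangle,\qquad w\mapsto\partial_w\xi.
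\end{equation}
The target has rank $c<k$, so $\II_\xi\neq0$.

\begin{lemm}\label{lemm:dependent}
Let $p\in U$, let $v\in T_pY$, and let $\eta\in A_p^*$ be independent of $\xi(p)$. Let $v_2,\ldots,v_c\in V$ be annihilated by $\xi(p)$ and $\eta$. Then the $k$ linear forms
\begin{equation}\label{eq:covectors}
\II_\xi(v,\cdot),\qquad \II_\eta(v,\cdot),\qquad w\mapsto\langle\partial_w\xi,v_i\rangle\quad(2\leq i\leq c)
\end{equation}
on $T_pY$ are linearly dependent.
\end{lemm}

\begin{proof}
Let $I$ be the set of pairs $(q,\Lambda)$, with $q$ a smooth point of $Y$ and $\Lambda\in\Gr(c,V)$, such that $\Lambda$ lies in the affine tangent space of $X$ at $q$ and meets the affine tangent space of $Y$ at $q$ nontrivially. The fiber of $I$ over $q$ is a Schubert divisor in $\Gr(c,2c+2)$. So $I$ is irreducible of dimension
\[
(c+1)+c(c+2)-1=c(c+3)=\dim\Gr(c,V).
\]
Since $c_1(Q)\cdot H^{c}=0$, Proposition \ref{prop:schubert} shows that the set \eqref{eq:locus} is empty for general $\Lambda$. Thus $I\to\Gr(c,V)$ is not dominant, and consequently none of its fibers has an isolated point.

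Linear dependence is a closed condition. The annihilator of $\xi(p)$ and $\eta$ contains $S_p$ with codimension $c-1$, so we may assume that $v\neq0$ and that $v_2,\ldots,v_c$ are independent modulo $S_p$. Set $v_1=\partial_vy\in S_p$ and $\Lambda=\langle v_1,\ldots,v_c\rangle$. Then $(p,\Lambda)\in I$.

Near $p$ the constant vectors $v_2,\ldots,v_c$ remain independent modulo $S$. We can therefore extend $\eta$ to a local section of $A^*$ which annihilates them. If $q$ is near $p$ and $(q,\Lambda)\in I$, then $S_q$ contains a vector of the form $v_1+\sum_{i\geq2}a_iv_i$. It follows that the $k$ functions
\[
\langle\xi,v_1\rangle,\quad\langle\eta,v_1\rangle,\quad\langle\xi,v_2\rangle,\quad\ldots,\quad\langle\xi,v_c\rangle
\]
vanish at $q$. By \eqref{eq:derivative}, their differentials at $p$ are the forms \eqref{eq:covectors} up to sign. If these forms were independent, then $(p,\Lambda)$ would be isolated in its fiber.
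\end{proof}

The map which sends a vector $v_i$ annihilated by $\xi(p)$ and $\eta$ to the form $w\mapsto\langle\partial_w\xi,v_i\rangle$ is the transpose of
\begin{equation}\label{eq:transpose}
T_pY\to V^*/\langle\xi,\eta\rangle,\qquad w\mapsto\partial_w\xi.
\end{equation}
So the last $c-1$ forms in \eqref{eq:covectors} can be chosen freely among the forms which vanish on the kernel of \eqref{eq:transpose}.

\begin{lemm}\label{lemm:ranktwo}
If $\II_\xi$ has rank at least $2$, then $Y$ lies in a $(k+1)$-plane.
\end{lemm}

\begin{proof}
In this case $K$ has rank less than $c$, so a general $\eta\in A_p^*$ is not in the image of \eqref{eq:K}. For such $\eta$ the map \eqref{eq:transpose} is injective, and the last $c-1$ forms in \eqref{eq:covectors} are arbitrary. Lemma \ref{lemm:dependent} then gives
\[
\II_\xi(v,\cdot)\wedge\II_\eta(v,\cdot)=0\qquad\text{for all }v.
\]
By continuity this holds for every $\eta$. Suppose that $\II_\xi(v,\cdot)$ and $\II_\xi(v',\cdot)$ are independent, and write $\II_\eta(v,\cdot)=\lambda\II_\xi(v,\cdot)$ and $\II_\eta(v',\cdot)=\lambda'\II_\xi(v',\cdot)$. The identity for $v+v'$ shows that $\lambda=\lambda'$. Such pairs $(v,v')$ are dense, so every $\II_\eta$ is a multiple of $\II_\xi$.

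Hence $N=\{\eta\in A^*\mid \II_\eta=0\}$ is a subbundle of rank $c$. Let $\eta$ be a section of $N$ and let $\partial_1,\ldots,\partial_k$ be coordinate vector fields. By \eqref{eq:derivative} each $\partial_l\eta$ is a section of $A^*$, so $\II_{\partial_l\eta}=\lambda_l\II_\xi$ for some function $\lambda_l$. Differentiating $\langle\eta,\partial_i\partial_jy\rangle=0$ gives
\[
\lambda_l\,\II_\xi(\partial_i,\partial_j)=-\langle\eta,\partial_l\partial_i\partial_jy\rangle,
\]
and therefore $\lambda_l\II_\xi(\partial_i,\cdot)=\lambda_i\II_\xi(\partial_l,\cdot)$ for all $i$ and $l$. As $\II_\xi$ has rank at least $2$, all $\lambda_l$ vanish. Thus $N$ is stable under differentiation, so it is a constant subspace of $V^*$. It provides $c$ independent linear forms vanishing on $Y$.
\end{proof}

\begin{lemm}\label{lemm:rankone}
If $\II_\xi$ has rank $1$, then the Gauss map of $Y$ has rank $1$.
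\end{lemm}

\begin{proof}
Now $K$ has rank $c$ and \eqref{eq:K} is an isomorphism, so $A^*$ is spanned by $\xi$ and the $\partial_w\xi$ with $w\in K$. Since $\II\neq 0$, it suffices to show that $\II(K,\cdot)=0$.

Take a nonzero $w\in K_p$ and set $\eta=\partial_w\xi$. The kernel of \eqref{eq:transpose} is spanned by $w$. For general $v$, the form $\II_\xi(v,\cdot)$ is nonzero and vanishes on $w$. We can choose the $v_i$ so that this form and the last $c-1$ forms in \eqref{eq:covectors} are a basis of the annihilator of $w$. By Lemma \ref{lemm:dependent} we get $\II_\eta(v,w)=0$. In other words, the tensor
\[
\beta(w,w',v)=\langle\partial_w\xi,\II(w',v)\rangle\qquad (w,w'\in K,\ v\in T_U)
\]
is skew in $w$ and $w'$. For $v\in K$ it is also symmetric in $w'$ and $v$, so it vanishes on $K\times K\times K$. Together with $\II_\xi(K,\cdot)=0$ this gives
\[
\II(K,K)=0.
\]

Fix a vector field $u$ transverse to $K$ and define $\iota:K\to A$ by $\iota(w)=\II(w,u)$. It remains to prove that $\iota=0$. Since $\langle\xi,\iota\rangle=0$, it is enough to show that the skew form $\beta(\cdot,\cdot,u)$ on $K$ vanishes. After shrinking $U$ we may assume that $\iota$ has constant rank.

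\textbf{Case 1: $\iota$ has rank at most $1$.} Then $\beta(\cdot,\cdot,u)$ is a skew form of rank at most $1$, so it is zero.

\textbf{Case 2: $\iota$ has rank at least $2$.} Let $\widehat K\subset S$ be spanned by $y$ and the $\partial_wy$ with $w\in K$. Below, $w,w',w''$ denote vector fields in $K$. Since $\II(K,K)=0$, we have $\partial_w\widehat K\subset S$, and there is a bilinear form $\alpha$ on $K$ with
\[
\partial_w\partial_{w'}y\equiv\alpha(w,w')\,\partial_uy\pmod{\widehat K}.
\]
It follows that
\[
[w,w']\equiv\bigl(\alpha(w,w')-\alpha(w',w)\bigr)u\pmod K,\qquad
\partial_{w''}\partial_w\partial_{w'}y\equiv\alpha(w,w')\,\iota(w'')\pmod S.
\]
Apply the identity $\partial_{w'}\partial_w-\partial_w\partial_{w'}=\partial_{[w',w]}$ to $\partial_wy$ and reduce modulo $S$. We obtain
\[
\alpha(w,w)\,\iota(w')=\bigl(2\alpha(w',w)-\alpha(w,w')\bigr)\,\iota(w).
\]
For a general pair, $\iota(w)$ and $\iota(w')$ are independent. So $\alpha(w,w')=2\alpha(w',w)$ for all pairs, and exchanging $w$ and $w'$ gives $\alpha=0$. In particular $K$ is closed under brackets.

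Now differentiate the identity $\langle\xi,\partial_{w'}\partial_uy\rangle=0$ along $w$. This gives $\beta(w,w',u)=-\langle\xi,\partial_w\partial_{w'}\partial_uy\rangle$, and hence
\[
\beta(w,w',u)-\beta(w',w,u)=-\II_\xi([w,w'],u)=0.
\]
So $\beta(\cdot,\cdot,u)$ is symmetric as well as skew, and it vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The inequality is the case $b=0$ of Theorem \ref{theo:moving}, and linear sections attain it by Lemma \ref{lemm:linearsections}(1). Suppose conversely that equality holds. By the same lemma it suffices to show that $Y$ lies in a $(k+1)$-plane. We may assume that $c=n-k\geq1$.

If $k>c+1$, we replace $X$ and $Y$ by their intersections with a general hyperplane. This preserves the smoothness of $X$, the irreducibility of $Y$, the condition $k>c$, and the numbers $c$, $\deg Y$ and $g(Y)$. It lowers the dimension of the linear span of $Y$ by exactly one. We may therefore assume \eqref{eq:reduced}. By Lemmas \ref{lemm:ranktwo} and \ref{lemm:rankone}, we may also assume that the Gauss map of $Y$ has rank $1$.

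Let $C$ be the smooth projective model of the Gauss image. By Theorem \ref{theo:gaussfibers} there is a subbundle $\cW\subset V\otimes\cO_C$ of rank $c+1$ whose general fibers are the cones over the fibers of the Gauss map. The natural map $T=\PP(\cW)\to Y$ is birational, and we use this resolution in \eqref{eq:defect}.

For $t\in C$, let $\delta_t:\cW_t\to V/\cW_t$ be the derivative of the family with respect to a local parameter. At a point $[x]\in\PP(\cW_t)$, the image of the differential of $T\to\PP(V)$ corresponds to the subspace of $V$ spanned by $\cW_t$ and $\delta_t(x)$. The tangent space of $Y$ is constant along a general fiber, so $\delta_t$ has rank one for general $t$. The kernels of the $\delta_t$ thus extend to a subbundle $\cW'\subset\cW$ of rank $c$, and the differential of $T\to\PP(V)$ drops rank along the divisor $\PP(\cW')$.

By Lemma \ref{lemm:flatten}, the strict transform of $\PP(\cW')$ is a component of $R$. Since $R\cdot H^{c}=0$, the image of $\PP(\cW')$ in $\PP(V)$ has dimension less than $c$. This means that the $(c-1)$-plane $\PP(\cW'_t)$ does not depend on $t$. So $Y$ is a cone whose vertex contains this plane, and we conclude by Lemma \ref{lemm:linearsections}(2).
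\end{proof}

\section{Families of linear spaces}

In the setting of Theorem \ref{theo:planes}, the cycle of Proposition \ref{prop:schubert} has codimension $k+1$ in a $\PP^k$-bundle. It therefore pushes forward to a divisor on the base.

\begin{proof}[Proof of Theorem \ref{theo:planes}]
Let $\cW\subset V\otimes\cO_{\wt B}$ be the tautological bundle, so that $c_1(\cW)=-\sigma$. Let $\pi:T=\PP(\cW)\to\wt B$ be the universal plane. We have
\[
K_T=\pi^*(K_{\wt B}+\sigma)-(k+1)H,\qquad \pi_*H^k=[\wt B],\qquad \pi_*H^{k+1}=\sigma.
\]
By assumption $T\to X$ is generically finite onto a subvariety of codimension $c=n-k-b=k$. We apply Lemma \ref{lemm:flatten} to the tangent bundle of $T$. Using $n=2k+b$, equation \eqref{eq:c1Q} becomes
\[
c_1(Q)+R=\pi^*(K_{\wt B}+\sigma)-(d-b-1)H.
\]
The class $(d-1)^k\,c_1(Q)\cdot H^k$ on $T'$ is effective by Proposition \ref{prop:schubert}. The class $R\cdot H^k$ is effective because $H$ is base point free. Hence
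\[
(d-1)^k\,\pi_*\mu_*\bigl((c_1(Q)+R)\cdot H^k\bigr)=(d-1)^k\bigl(K_{\wt B}+\sigma-(d-b-1)\sigma\bigr)
\]
is the class of an effective divisor. The last assertion follows because $\sigma$ is big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:odd}]
Suppose first that $F_k(X)$ contains a surface. Its planes sweep out a subvariety $Y$ of dimension $k+1$ or $k+2$. If $\dim Y=k+2$, then Theorem \ref{theo:moving} with $b=2$ gives $-2\geq d-5$, which is false. If $\dim Y=k+1$, then a general point of $Y$ lies on infinitely many of the planes. These planes fill $Y$ and lie in the tangent space at that point, so $Y$ is a linear space. This contradicts Theorem \ref{theo:main}. Thus $\dim F_k(X)\leq1$.

Let $B\subset F_k(X)$ be a curve with normalization $\wt B$. Its planes sweep out a subvariety $Y$ of dimension $k+1$. Let $m=\deg Y$ and let $\nu$ be the degree of the map from the universal plane over $\wt B$ to $Y$, so that $\deg\sigma=\nu m$. A curve of degree $m$ has $2g-2\leq m(m-3)$, so Theorem \ref{theo:main} implies that $m\geq d$. By Theorem \ref{theo:planes},
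\[
2g(\wt B)-2\geq (d-3)\nu m\geq d(d-3),
\]
which is the claimed bound. Note also that if $\nu=1$, then a general curve section of $Y$ is birational to $B$, and so $g(Y)=g(\wt B)$.

Suppose that the planes of $B$ contain a common $(k-1)$-plane. Then $\nu=1$, and $Y$ is a linear section by Lemma \ref{lemm:linearsections}(2). Hence $g(\wt B)=\frac{(d-1)(d-2)}{2}$.

Suppose conversely that $g(\wt B)=\frac{(d-1)(d-2)}{2}$. Then $\nu=1$ and $m=d$, so $Y$ attains equality in Theorem \ref{theo:main}. Thus $Y=X\cap\Pi$ for a $(k+2)$-plane $\Pi$, and $\dim\Sing Y\leq k-1$ by Lemma \ref{lemm:linearsections}(1). Write a general plane of the family as $P=\{z_1=z_2=0\}\subset\Pi$, and write $\Phi|_\Pi=z_1u_1+z_2u_2$. A nonzero tangent vector to $B$ at $P$ gives linear forms $\ell_1,\ell_2$ on $P$, not both zero, with
\[
\ell_1u_1|_P+\ell_2u_2|_P=0.
\]
The forms $u_1|_P$ and $u_2|_P$ have degree $d-1>1$, so they have a nonconstant common factor. The zero set of this factor has dimension $k-1$ and lies in $\Sing Y$. Hence $P$ contains a $(k-1)$-dimensional component of $\Sing Y$. There are finitely many such components, so one of them lies in every plane of the family. It is contained in the intersection of two distinct $k$-planes, so it is a $(k-1)$-plane.
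\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:finite}]
Fix an embedding $K\subset\CC$ and set $k=\lfloor n/2\rfloor$. If $n=2k$, then applying Theorem \ref{theo:moving} with $b=1$ to a curve in $F_k(X_\CC)$ would give $-2\geq d-4$. So $F_k(X_\CC)$ is finite. If $n=2k+1$, then by Theorem \ref{theo:odd} every component of $F_k(X_\CC)$ is a point or a curve of geometric genus at least $3$. After enlarging $K$, these components are defined over $K$. By Faltings's theorem \cite{Fal83} each of them has finitely many $K$-points.
\end{proof}

\begin{exam}
Let $X\subset\PP^4$ be a smooth quartic threefold. By Theorem \ref{theo:odd}, every curve of lines on $X$ has geometric genus at least $3$, whether or not $F_1(X)$ is reduced along it. The curves of genus $3$ correspond to the hyperplane sections of $X$ which are cones. On a smooth quintic threefold the same holds with $6$ in place of $3$. In particular, neither threefold contains a surface ruled by lines over a rational or elliptic curve.
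\end{exam}

\end{document}
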